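\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[top=30truemm,bottom=30truemm,left=20truemm,right=20truemm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{conj}[lem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{ntn}{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\inv}{^{-1}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\LG}{{}^LG}
\newcommand{\LM}{{}^LM}
\newcommand{\LH}{{}^LH}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sH}{\mathsf{H}}
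\newcommand{\sT}{\mathsf{T}}
\newcommand{\bP}{\overline{P}}
\newcommand{\txi}{\tilde{\xi}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hck}{\mathrm{Hck}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\Sat}{\mathrm{Sat}}

\title{Local intertwining relation for $p$-adic reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectral action of Fargues and Scholze labels representations of a $p$-adic reductive group by representations of the component group of an $L$-parameter.
We formulate and prove a local intertwining relation for these labels, for every quasi-split group and every $p$, when the parameter is trivial on $\mathrm{SL}_2$.
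On the other pure inner forms it holds with a normalizing constant that is independent of the parameter.
The main step, valid for arbitrary inducing representations, is that Hecke operators commute with the standard intertwining operators.
\end{abstract}

\tableofcontents

\section{Introduction}
Arthur's classification \cite{art13} describes the representations of a quasi-split classical group in two steps.
They are first sorted into packets, and the members of each packet are then labelled by representations of a finite group.
The same is expected of every reductive group.
Let $F$ be a $p$-adic field with Weil group $W_F$, and $G$ a quasi-split connected reductive group over $F$.
For an $L$-parameter $\phi$, let $S_\phi$ be its centralizer in $\hat G$, and put $\cS_\phi=\pi_0(S_\phi)$.
In Vogan's form \cite{vog}, the local Langlands correspondence predicts the following:
\begin{conj}
\begin{enumerate}[(1)]
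\item The irreducible tempered representations of the pure inner forms of $G$ are partitioned into finite packets $\Pi_\phi$, indexed by the tempered parameters $\phi:W_F\times\mathrm{SL}_2(\C)\to\LG$.
\item A Whittaker datum determines a bijection $\eta\mapsto\pi_\eta$ from $\Irr(\cS_\phi)$ onto $\Pi_\phi$, for which $\pi_1$ is generic.
\end{enumerate}
\end{conj}
For general $G$, Fargues--Scholze \cite{fs} attached a semisimple parameter to every irreducible representation, and constructed an action of the vector bundles on the stack of parameters.
When $\phi$ is trivial on $\mathrm{SL}_2(\C)$, this spectral action produces from $\pi_1$ a representation $\pi_\eta$ for every $\eta$.
These are the labels used in this paper.

If $\phi$ factors through a Levi subgroup, the members of $\Pi_\phi$ are constituents of induced representations.
The local intertwining relation tells which constituent carries which label, in terms of the action of normalized intertwining operators.
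It was conjectured for all groups by Arthur \cite[\S7]{art89}.
For quasi-split classical groups it is proved in \cite{art13}, \cite{mok}, and \cite{agikms}.
Inner forms of unitary, odd orthogonal, and general linear groups are treated in \cite{kmsw}, \cite{ish24}, and \cite{akms}, and metaplectic groups by Ishimoto \cite{ish}.
All of these proofs rest on a comparison with $\mathrm{GL}_N$ or on the theta correspondence.
For a general $p$-adic group, Shahidi \cite{sha81}, \cite{sha90} and Keys--Shahidi \cite{ks} determined the action on the generic constituents.
Their method gives no information when the inducing representation has no Whittaker model.
Our aim is to treat such inducing representations, on all groups at once.

Let us state the result.
Let $P=MN$ be a standard parabolic subgroup, and $\sigma$ an irreducible generic unitary representation of $M(F)$ whose Fargues--Scholze parameter $\phi$ is discrete for $M$.
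The spectral action on $\sigma$ gives representations $\sigma_\xi$, indexed by the representations $\xi$ of the component group $\cS_M\subset\cS_\phi$ for $M$.
Let $u\in S_\phi$ normalize $\LM$, and suppose that its Weyl element fixes $\sigma$.
Write $x_u$ for the image of $u$ in $\cS_\phi$.
To an isomorphism $\txi$ from the $u$-conjugate of $\xi$ to $\xi$ we attach in \S\ref{io} a normalized self-intertwining operator $R_P(u,\txi)$ of $I_P(\sigma_\xi)$.
Its normalizing factor is the same for all $\xi$.
The main theorem (Theorem \ref{main}) contains the following:
\begin{thm}\label{intro1}
For every representation $\eta$ of $\cS_\phi$ and every $h\in\Hom_{\cS_M}(\eta,\xi)$, there is a natural map $j_h:\pi_\eta\to I_P(\sigma_\xi)$, and
\[
R_P(u,\txi)\circ j_h=j_{\txi\circ h\circ\eta(x_u)\inv}.
\]
In particular, if $\eta$ is a character extending $\xi$, then $\pi_\eta$ is a direct summand of $I_P(\sigma_\xi)$ on which $R_P(u,\txi)$ is the scalar $\txi\cdot\eta(x_u)\inv$.
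\end{thm}
There is no restriction on $p$, on the ramification, or on the Dynkin type of $G$.

Gan--Ichino \cite{gi} and Ishimoto \cite{ish} carry the relation from one group to another by showing that the theta correspondence commutes with intertwining operators.
We follow this plan with the Hecke operators of \cite{fs} in place of the Weil representation, and carry the relation from the generic member of a packet to the others.
For a representation $V$ of $\LG$, let $\sH_V$ be the cohomology of the corresponding Hecke operator on representations (\S\ref{hecke}).
The key result (Proposition \ref{key}) is the following:
\begin{thm}\label{intro2}
Let $\sigma$ be any irreducible representation of $M(F)$, and let $P,P'$ be parabolic subgroups with Levi subgroup $M$.
There are natural maps $\rho_P:\sH_V(I_P(\sigma))\to I_P(\sH_V(\sigma))$.
After a very general unramified twist of $\sigma$, they are surjective, and the standard intertwining operators satisfy
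\[
\rho_{P'}\circ\sH_V(J_{P'|P}(\sigma))=c\cdot J_{P'|P}(\sH_V(\sigma))\circ\rho_P.
\]
Here $c=1$ on $G(F)$, and on each other pure inner form $c$ is a nonzero constant independent of $\sigma$ and $V$.
\end{thm}
The proof uses the geometric Eisenstein series of \cite{hi} and \cite{hhs}, and the filtration on their Hecke translates.
That filtration is not new.
It goes back to Braverman--Gaitsgory \cite{bg}, was used for Borel subgroups by Hamann \cite{ham}, and is part of the program announced in \cite{hhs}.
The new point is its compatibility with the open Bruhat cell, which is what defines $J_{P'|P}$.
We check this on extreme weights by counting degrees of line bundles, and pass to all weights by tensoring with a very dominant representation, much as in the Pl\"ucker formalism of \cite{bg}.
A different link between intertwining operators and the stack of parameters, conditional on the categorical Langlands conjecture, is given by Chen \cite{chen}.

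Theorem \ref{intro1} falls short of Arthur's full conjecture in three respects.
First, the labels of Fargues--Scholze are expected to agree with the labels given by ordinary and twisted endoscopy (see \cite{hkw} and \cite{kv} for evidence), but we do not prove this, nor the irreducibility of $\pi_\eta$.
Second, for parameters that are nontrivial on $\mathrm{SL}_2(\C)$ we obtain only the partial result of Theorem \ref{discrete}.
Third, on the nontrivial pure inner forms we do not evaluate the constant $c$.

\begin{ntn}
Fix a prime $\ell\neq p$ and an isomorphism $\overline{\mathbb{Q}}_\ell\cong\C$.
All representations and sheaves have coefficients in this field.
Representations of $p$-adic groups are smooth.
For a complex algebraic group $H$, we write $\Rep(H)$ for its finite dimensional algebraic representations.
If $g$ normalizes $H$ and $U\in\Rep(H)$, we put $g_*U=U\circ\Ad(g)\inv$.
A point of a complex torus is \emph{very general} if it avoids a suitable countable union of proper closed subsets.
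Such points are Zariski dense.
\end{ntn}

\section{Reductive groups and their dual groups}
\subsection{Pure inner forms}
Fix a pinning of $G$ over $F$ and a nontrivial additive character of $F$.
They determine Whittaker data for $G$ and its standard Levi subgroups, to which the word generic refers.
Fix a standard Levi subgroup $M$.
Let $\mathcal{P}(M)$ be the set of parabolic subgroups with Levi subgroup $M$, and $W(M)$ the relative Weyl group.
The opposite of $P\in\mathcal{P}(M)$ is denoted by $\bP$.

By a representation of $G_\bullet$ we mean a family of representations of the pure inner forms $G_b(F)$, $b\in H^1(F,G)$.
A representation of $G(F)$ is a family concentrated at $b=1$.
The map $H^1(F,M)\to H^1(F,G)$ is injective.
We write $I_P$ and $r_P$ for normalized parabolic induction and the normalized Jacquet functor between $M_\bullet$ and $G_\bullet$.

\subsection{Dual groups}
Let $\Gamma$ be the finite quotient of $W_F$ that acts faithfully on $\hat G$.
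Put $\LG=\hat G\rtimes\Gamma$ and $\LM=\hat M\rtimes\Gamma\subset\LG$, and
\[
Z=Z(\hat M)^\Gamma,\qquad A=Z^\circ.
\]
Since $\Gamma$ acts faithfully on the based root datum, $Z$ is the centralizer of $\LM$ in $\LG$.
If $V$ is a representation of $\LM$, or of a power of it, we write $V=\bigoplus_\nu V_\nu$, $\nu\in X^*(A)$, for its decomposition under the diagonal action of $A$.

The torus $A$ is dual to the maximal split quotient torus $M'$ of $M$.
So each $a\in A$ defines an unramified character of $M'(F)$, and hence of each $M_b(F)$.
We write $\tau_a$ for the corresponding twist of a representation $\tau$, and $\tau_A=\tau\otimes\cO(A)$ for the universal twist.

\section{Hecke operators and $L$-parameters}
In this section, $H$ is $G$ or one of its Levi subgroups.

\subsection{Hecke operators}\label{hecke}
Let $\Bun_H$ be the stack of $H$-bundles on the Fargues--Fontaine curve.
As in \cite{hhs}, we use the six-functor formalism $D(-)$ obtained from \cite{sch} by $\ell$-adic realization.
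It satisfies excision, and on $\Bun_H$ it is the category used in \cite{fs}.

For a finite set $I$, let $\Hck_H$ be the stack of modifications with legs in $\Div^I$.
It has a source map $h_1$ and a target map $h_2$.
A sheaf $\cK$ on it with bounded support is the kernel of a functor $T_\cK(\cF)=h_{2!}(h_1^*\cF\otimes\cK)$, where we keep the legs as parameters.
For $V\in\Rep((\LH)^I)$, let $\Sat_V$ be the Satake sheaf and $T_V$ the corresponding functor.
By \cite[\S IX.2]{fs}, $T_V\cF$ lies in a full stable subcategory of $D(\Bun_H\times\Div^I)$ whose objects we regard as objects of $D(\Bun_H)$ with an action of $W_F^I$.
The underlying object depends only on the restriction of $V$ to the diagonal $\hat H$, and is functorial in it.
We call this property \emph{fusion}.
Convolution gives $T_{V\otimes V'}=T_VT_{V'}$.

The bundles with trivial Newton point form an open substack
\[
i:\Bun_H^0=\bigsqcup_{b\in H^1(F,H)}[*/H_b(F)]\lra\Bun_H.
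\]
We put
\[
\sT_V=i^*T_Vi_!,\qquad \sH_V(\tau)=\bigoplus_jH^j(\sT_V\tau).
\]
If $\tau$ has finite length, so does the representation $\sH_V(\tau)$ of $H_\bullet$, because $T_V$ preserves compactness and admissibility \cite[Theorem IX.2.2]{fs}.

The connected components of $\Bun_M$ are indexed by $X^*(Z)$.
We choose the sign so that $T_U$ shifts them by $\zeta$ if $Z$ acts on $U$ by $\zeta$.
The image of the index in $X^*(A)$ is called the \emph{degree}.
The degree of a modification is the degree of its target minus that of its source.

\begin{lem}\label{twist}
We have $\sH_U(\tau_a)=\sH_U(\tau)_a$ and $\sH_U(\tau_A)=\sH_U(\tau)_A$, compatibly with specialization.
\end{lem}
\begin{proof}
Only modifications of degree $0$ contribute to $\sT_U$.
Such a modification, having one leg, induces an isomorphism of $M'$-bundles.
The twisting character is pulled back from $\Bun_{M'}$, so the projection formula applies.
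\end{proof}

\subsection{The spectral action}\label{spectral}
For $V,V'\in\Rep(\LH)$, let $\cH_H(V,V')$ be the space of $\hat H$-equivariant maps from the scheme of parameters $Z^1(W_F,\hat H)$ to $\Hom(V,V')$.
Put $\cO_H=\cH_H(1,1)$.
Given $Y\in\Rep((\LH)^I)$, maps $x:V\to Y$ and $x':Y\to V'$ equivariant for the diagonal $\hat H$, and $(\gamma_i)\in W_F^I$, we have the element
\begin{equation}\label{exc}
\phi\mapsto x'\circ Y((\phi(\gamma_i))_i)\circ x
\end{equation}
of $\cH_H(V,V')$.
Linear combinations of such data are called \emph{excursion morphisms}.
Each connected component of $Z^1(W_F,\hat H)$ is closed in a power of $\hat H$, so on it every element of $\cH_H(V,V')$ is an excursion morphism.
An excursion morphism for $G$ restricts to one for $M$.

We use the following results \cite[Corollary X.1.3, Theorem IX.0.5]{fs}:
\begin{thm}\label{fsthm}
\begin{enumerate}[(1)]
\item There are maps $\cH_H(V,V')\to\Hom(T_V,T_{V'})$ compatible with composition and tensor products.
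The element \eqref{exc} acts by $T_{x'}\circ(\gamma_i)\circ T_x$.
\item The ring $\cO_H$ acts on an irreducible representation by evaluation at a semisimple parameter $\phi:W_F\to\LH$.
This parameter is compatible with twisting by characters and with normalized parabolic induction.
\end{enumerate}
\end{thm}
We write $\fm_\phi\subset\cO_H$ for the maximal ideal of $\phi$.
By (1), the action of $\cO_H$ commutes with Hecke operators.
Moreover, the endomorphism of $T_V$ defined by $e\in\cH_H(V,V)$ is killed by the characteristic polynomial of $e$, which has coefficients in $\cO_H$.
We refer to this as the Cayley--Hamilton identity.

\section{Fargues--Scholze packets and the main theorem}
Let $P=MN$ be standard, and let $\sigma$ be an irreducible generic unitary representation of $M(F)$ with parameter $\phi$.
Let $S_M$ and $S_\phi$ be the centralizers of $\phi$ in $\hat M$ and $\hat G$.
In this section we assume that $\phi$ is \emph{discrete} for $M$, i.e., $S_M^\circ=A$.
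Then $\sigma$ is supercuspidal by Theorem \ref{fsthm} (2), and $A$ is a maximal torus of the reductive group $S_\phi^\circ$.
The group $\cS_M=S_M/A$ is a normal subgroup of $\cS_\phi$.

\subsection{Packets for $M$}\label{packM}
The action of $W_F$ on $\Lie\hat M$ through $\phi$ has finite image.
By Tate duality its $H^2$ vanishes, and its $H^1$ is $\Lie A$.
So the unramified twists of $\phi$ form an \'etale slice to its orbit, and $S_M$ acts trivially on this slice.
By Luna's theorem the ideal $\fm_\phi$ cuts out the reduced orbit.
Hence
\[
\cH_M(U,U')/\fm_\phi=\Hom_{S_M}(U,U').
\]
Every representation of $S_M$ is a summand of some $U|_{S_M}$.
Therefore $U\mapsto\sH_U(\sigma)$ extends to an additive functor
\[
\xi\mapsto\sigma_\xi
\]
from $\Rep(S_M)$ to representations of $M_\bullet$ of finite length.
This is the construction of \cite[\S X.2]{fs}.
We apply it to representations of $\cS_M$.

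\subsection{Packets for $G$}\label{packG}
Let $\pi$ be the generic constituent of $I_P(\sigma)$.
The algebra $\cH_G(V,V)/\fm_\phi$ surjects onto $\End_{S_\phi}(V)$, and the kernel is a nil ideal by the Cayley--Hamilton identity.
Thus idempotents lift, uniquely up to conjugacy.
Given $\eta\in\Rep(S_\phi)$, choose $V\in\Rep(\LG)$ and an excursion endomorphism $e$ of $V$ which is idempotent modulo $\fm_\phi$ and satisfies $e(\phi)V\cong\eta$.
Put
\[
\pi_\eta=e\,\sH_V(\pi).
\]
Its isomorphism class is independent of the choices, as one sees by comparing two idempotents on $V\oplus V'$.

\subsection{The main theorem}
Let $W_\sigma\subset W(M)$ be the stabilizer of $\sigma$.
An element $u$ of the normalizer of $A$ in $S_\phi$ has an image $w_u\in W(M)$.
These images form the stabilizer $W_\phi$ of the class of $\phi$, which contains $W_\sigma$.
Let $W_\phi^\circ$ be the subgroup coming from $S_\phi^\circ$.
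Let $\NN$ be the group of those $u$ with $w_u\in W_\sigma$, modulo $A$.
We have an exact sequence and a homomorphism
\[
1\lra\cS_M\lra\NN\lra W_\sigma\lra1,\qquad\qquad \NN\lra\cS_\phi,\quad u\mapsto x_u.
\]
For $\xi\in\Rep(\cS_M)$, $u\in\NN$, and an isomorphism $\txi:u_*\xi\to\xi$, let $R_P(u,\txi)$ be the operator on $I_P(\sigma_\xi)$ defined in \S\ref{io} below.
For $\xi=1$ and $\txi=1$ it is Shahidi's operator $R_P(w_u,\sigma)$.
On $G_b(F)$ its definition contains a constant $c(b,w_u)$, which amounts to a choice of Haar measure with values in $\C$.

\begin{thm}\label{main}
There are constants $c(b,w)\in\C^\times$, independent of $\sigma$ and with $c(1,w)=1$, for which the following hold.
\begin{enumerate}[(1)]
\item The operators $R_P(u,\txi)$ are well defined, and $R_P(u,\txi)R_P(u',\txi')=R_P(uu',\txi\txi')$.
\item For $\eta\in\Rep(\cS_\phi)$, the representation $\pi_\eta$ is naturally the subspace of $I_P(\sigma_\eta)$ fixed by all $R_P(u,\eta(x_u))$, $u\in\NN$.
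For $h\in\Hom_{\cS_M}(\eta,\xi)$, the restriction $j_h$ of $I_P(\sigma_h)$ to $\pi_\eta$ satisfies
\[
R_P(u,\txi)\circ j_h=j_{\txi\circ h\circ\eta(x_u)\inv}.
\]
\item The map
\[
j:\bigoplus_{\eta\in\Irr(\cS_\phi)}\pi_\eta\otimes\Hom_{\cS_M}(\eta,\xi)\lra I_P(\sigma_\xi)
\]
is surjective if $R_P(w,\sigma)=1$ for all $w\in W_\sigma\cap W_\phi^\circ$, in particular if $S_\phi^\circ$ is a torus.
It is injective if $W_\sigma=W_\phi$, in particular if $\sigma$ is the only generic representation with parameter $\phi$.
\end{enumerate}
\end{thm}

The two conditions in (3) concern only the generic representation $\sigma$, and both follow from Arthur's conjectural description of its $R$-group.
When they hold, we can take traces in (2) and use $\eta^\vee=\bigoplus_\xi\xi^\vee\otimes\Hom_{\cS_M}(\eta,\xi)$.
This gives the relation in its usual form: for a test function $f$,
\[
\sum_{\substack{\xi\in\Irr(\cS_M)\\ u_*\xi\cong\xi}}\tr(\txi\inv)\,\tr\bigl(R_P(u,\txi)I_P(\sigma_\xi,f)\bigr)
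=\sum_{\eta\in\Irr(\cS_\phi)}\tr\eta(x_u\inv)\,\tr\pi_\eta(f).
\]

Theorem \ref{main} is deduced from Proposition \ref{key} in \S\ref{red}.
The proof of that proposition occupies \S\ref{prep} and \S\ref{proof}.

\section{Intertwining operators}
\subsection{Representatives of a Weyl group element}\label{weyl}
Let $w\in W(M)$.
Lift it to the Weyl element that permutes the simple roots of $M$, and let $n_w\in G(F)$ and $\hat w\in\hat G^\Gamma$ be the Tits representatives of this lift.
The automorphism $\theta_w=\Ad(n_w)$ of $M$ preserves the pinning, and on the Satake category it induces the pinned automorphism $\Ad(\hat w)$ of $\LM$.
Transport of structure gives isomorphisms
\[
t_w:\theta_{w*}T_U\cong T_{\hat w_*U}\,\theta_{w*},
\]
for any number of legs, compatible with fusion.
For $V\in\Rep(\LG)$, composition with $V(\hat w):\hat w_*V\to V$ gives
\[
t_{w,V}:\theta_{w*}T_V\cong T_V\,\theta_{w*}
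\]
on $D(\Bun_M)$.

For $P_1\in\mathcal{P}(M)$, conjugation by $n_w$ identifies $\Bun_{P_1}$ with $\Bun_{wP_1}$ over $\Bun_G$.
We obtain $l_w:I_{P_1}(\tau)\cong I_{wP_1}(\theta_{w*}\tau)$.
On $G(F)$ this is left translation by $n_w$, and on $G_b(F)$ it is left translation by a representative of $w$.

\subsection{Unnormalized operators}\label{unnorm}
Fix Haar measures on the unipotent groups involved.
For a representation $\tau$ of $M_\bullet$ of finite length, let
\[
J_{P'|P}(\tau_a):I_P(\tau_a)\lra I_{P'}(\tau_a)
\]
be the standard intertwining operator.
It is rational in $a$ and functorial in $\tau$.
Up to the normalization of measures, it is a product of operators for adjacent parabolic subgroups, each induced from a Levi subgroup in which they become opposite.

The open and the closed Bruhat cell give maps
\[
\iota:\tau\lra r_{\bP}I_P(\tau),\qquad \epsilon:r_{\bP}I_{\bP}(\tau)\lra\tau.
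\]
For very general $a$, the other terms of the geometric lemma have no central exponent in common with $\tau_a$.
Hence
\begin{equation}\label{char}
\Hom(I_P(\tau_a),I_{\bP}(\tau_a))\lra\End(\tau_a),\qquad J\mapsto\epsilon\circ r_{\bP}(J)\circ\iota,
\end{equation}
is bijective.
It sends $J_{\bP|P}(\tau_a)$ to the identity, when $\iota$ is formed with the same measure.
See \cite[\S IV.1, \S IV.3]{wal} for these facts.

\subsection{Normalized operators}\label{io}
Let $P$ be standard, let $\sigma$ be any generic discrete series representation of $M(F)$, and let $w\in W_\sigma$.
Let $C(a,w,\sigma)$ be Shahidi's local coefficient.
It is the rational function such that $C(a,w,\sigma)\,l_w\circ J_{w\inv P|P}(\sigma_a)$ preserves the Whittaker functionals given by Jacquet integrals.
It is a product of $\gamma$-factors and Langlands constants \cite[Theorem 3.5]{sha90}.
For a representation $\tau$ of $M_\bullet$, put
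\[
\mathcal{R}(w,\tau)=c(b,w)\,l_w\circ\bigl[C(a,w,\sigma)J_{w\inv P|P}(\tau_a)\bigr]_{a=1}:I_P(\tau)\lra I_P(\theta_{w*}\tau)
\]
on the component $b$, provided that the bracket is regular at $a=1$.

For $\tau=\sigma$ it is regular \cite[\S3]{sha81}.
Let $\cA_w:\theta_{w*}\sigma\to\sigma$ be the isomorphism that preserves a Whittaker functional, and put
\[
R_P(w,\sigma)=I_P(\cA_w)\circ\mathcal{R}(w,\sigma).
\]
These operators fix the Whittaker functional and form a representation of $W_\sigma$.
They span $\End(I_P(\sigma))$ by Harish-Chandra's commuting algebra theorem \cite[Theorem 5.5.3.2]{sil}.
So their fixed space is irreducible and generic:
\begin{equation}\label{gen}
\pi=I_P(\sigma)^{W_\sigma}.
\end{equation}

Now assume that $\phi$ is discrete for $M$.
Let $u\in S_\phi$ normalize $A$ with $w=w_u\in W_\sigma$, and write $u=\hat wm$ with $m\in\hat M$.
For $U\in\Rep(\LM)$, the maps $t_w$, $\cA_w$, and $U(m)\inv:\hat w_*U\to u_*U$ give
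\[
\cA_u:\theta_{w*}\sH_U(\sigma)\cong\sH_{\hat w_*U}(\theta_{w*}\sigma)\cong\sH_{u_*U}(\sigma).
\]
This carries an excursion morphism to its $u$-conjugate, which has the same value at $\phi$ because $u$ centralizes $\phi$.
So $\cA_u$ is natural for $\Hom_{S_M}(U,U')$, and it extends to a natural isomorphism $\cA_u:\theta_{w*}\sigma_\xi\cong\sigma_{u_*\xi}$.
Note that it is built from $M$, $\theta_w$, and $m$ alone, without reference to $G$.
For $\xi\in\Rep(\cS_M)$ it depends only on the class of $u$ in $\NN$.
We define
\[
R_P(u,\txi)=I_P(\sigma_{\txi}\circ\cA_u)\circ\mathcal{R}(w,\sigma_\xi).
\]
Since $V(u)V(m)\inv=V(\hat w)$ for $V\in\Rep(\LG)$, we have
\begin{equation}\label{AV}
\sigma_{V(u)}\circ\cA_u=\cA_{w,V},\qquad\text{where }\ \cA_{w,V}=\sH_V(\cA_w)\circ t_{w,V}.
\end{equation}
The map $\cA_{w,V}$ is defined whether or not $\phi$ is discrete, and it commutes with the excursion morphisms for $G$.

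\subsection{Reduction}\label{red}
Call a function $c:H^1(F,M)\to\C^\times$ a \emph{universal constant} if $c(1)=1$ and $c$ depends only on the groups, the Weyl element, and the fixed normalizations.
In particular it depends neither on $V$ nor on any representation of $M(F)$.

\begin{prop}\label{key}
For $P\in\mathcal{P}(M)$ and $V\in\Rep(\LG)$, there are maps
\[
\rho_P:\sT_VI_P(\tau)\lra I_P(\sT_V\tau),
\]
natural in the representation $\tau$ of $M(F)$, with the following properties.
\begin{enumerate}[(a)]
\item The map $\rho_P$ commutes with the excursion morphisms for $G$.
These act compatibly on its fibre and preserve a finite filtration of it.
The graded pieces are obtained by applying an exact functor to the objects $T_{V_\nu}i_!\tau$ with $\nu\neq0$, and on them an excursion morphism acts through its restriction to $M$.
\item For $w\in W(M)$, we have $\rho_{wP}\circ\sT_V(l_w)=c\cdot I_{wP}(t_{w,V})\circ l_w\circ\rho_P$ with a universal constant $c$.
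\item Let $\tau$ be irreducible and $a$ very general.
Then $\rho_P$ is split surjective for $\tau_a$, and for $P'\in\mathcal{P}(M)$ we have on cohomology
\[
\rho_{P'}\circ\sH_V(J_{P'|P}(\tau_a))=c\cdot J_{P'|P}(\sH_V(\tau)_a)\circ\rho_P
\]
with a universal constant $c$.
\end{enumerate}
\end{prop}

We define $c(b,w)$ to be the product of the constant in (c) for $P'=w\inv P$ and the constant in (b) for $w\inv P$ and $w$.
The proposition has the following consequence, in which the semisimple parameter need not be discrete.

\begin{thm}\label{discrete}
Let $\sigma$ be a generic discrete series representation of $M(F)$, with semisimple parameter $\phi$.
Let $\eta\in\Rep(S_\phi)$ be trivial on $A$.
Choose $V$ and $e$ as in \S\ref{packG}, and put $\Sigma=e\,\sH_V(\sigma)$.
Then $\mathcal{R}(w,\Sigma)$ is defined for all $w\in W_\sigma$, and $\rho_P$ induces an isomorphism
\[
e\,\sH_V(I_P(\sigma))\cong I_P(\Sigma)
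\]
which carries $\sH_V(R_P(w,\sigma))$ to $I_P(\cA_{w,V})\circ\mathcal{R}(w,\Sigma)$.
In particular, the latter operators form a representation of $W_\sigma$ whose fixed space is $\pi_\eta$.
\end{thm}
\begin{proof}[Proof, assuming Proposition \ref{key}]
Since $I_P(\sigma)$ is semisimple, it is killed by $\fm_\phi$.
So $e$ is idempotent on $\sH_V(I_P(\sigma))$, and also on $\sH_V(\sigma)$.
Let $g(X)\in\cO_M[X]$ be the characteristic polynomial of the restriction of $e$ to $M$, acting on $\bigoplus_{\nu\neq0}V_\nu$.
Its coefficients act on $\sigma_A$ through elements of $\cO(A)$, by Schur's lemma.
As $\eta$ is trivial on $A$, the projector $e(\phi)$ kills $V_\nu$ for $\nu\neq0$.
Thus $g$ specializes to a power of $X$ at $a=1$.

By (a) and the Cayley--Hamilton identity, for large $k$ the operator $e'=e\,g(e)^k$ kills the cohomology of the fibre of $\rho_P$, both for $\sigma_A$ and for $\sigma$.
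For $\sigma$ it is a power of $e$.
This proves that $\rho_P$ is an isomorphism on the images of $e$.

Next we claim that every $x\in e\,\sH_V(I_P(\sigma))$ is the specialization of some $\tilde x\in\sH_V(I_P(\sigma_A))$.
By Lemma \ref{twist}, $\rho_P(x)$ lifts to an element $\tilde y$ of $I_P(\sH_V(\sigma_A))$.
The long exact sequence shows that $e'\tilde y=\rho_P(x_1)$ for some $x_1$.
The specialization of $\tilde x=ex_1$ lies in the image of $e$ and is mapped to $\rho_P(x)$, so it equals $x$.

Put $P'=w\inv P$.
Since $I_P(\sigma_A)$ is finitely generated, there is $d\in\cO(A)$ with $d(1)=1$ such that $d(a)C(a,w,\sigma)J_{P'|P}(\sigma_a)$ comes from a map $\tilde J:I_P(\sigma_A)\to I_{P'}(\sigma_A)$.
By (c),
\[
\bigl(\rho_{P'}\sH_V(\tilde J)\tilde x\bigr)_a=c\cdot d(a)\,C(a,w,\sigma)\,J_{P'|P}(\sH_V(\sigma)_a)\,(\rho_P\tilde x)_a
\]
for very general $a$, and hence as rational functions.
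The left side is regular.
Project both sides to the summand $\Sigma$ of $\sH_V(\sigma)$.
At $a=1$ the projections of the sections $\rho_P\tilde x$ take all values in $I_P(\Sigma)$.
Apply Nakayama's lemma to the vectors fixed by a compact open subgroup.
We find that $C(a,w,\sigma)J_{P'|P}(\Sigma_a)$ is regular at $a=1$, so we may set $a=1$ in the projected identity.
Combining the result with (b) and with the naturality of $\rho_P$ for $\cA_w$ gives the assertion on $R_P(w,\sigma)$.
The last assertion follows from \eqref{gen} by averaging over $W_\sigma$.
\end{proof}

\begin{prop}
Proposition \ref{key} implies Theorem \ref{main}.
\end{prop}
\begin{proof}
Apply Theorem \ref{discrete} to $\eta\in\Rep(\cS_\phi)$.
Then $\Sigma=\sigma_\eta$.
By \eqref{AV} and the naturality of $\cA_u$, the operator $I_P(\cA_{w,V})\circ\mathcal{R}(w,\Sigma)$ is $R_P(u,\eta(x_u))$, for any $u\in\NN$ over $w$.
This gives the first assertion of (2).

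Every $\xi$ is a summand of some $\eta|_{\cS_M}$.
Hence
\[
R_\xi(u)=I_P(\cA_u)\circ\mathcal{R}(w_u,\sigma_\xi):I_P(\sigma_\xi)\lra I_P(\sigma_{u_*\xi})
\]
is defined, and it is natural in $\xi$.
The multiplicativity of $R_P(u,\eta(x_u))$ says that $R_{u'_*\xi}(u)R_\xi(u')=R_\xi(uu')$ for $\xi=\eta|_{\cS_M}$.
This passes to summands and proves (1).
Naturality also gives
\[
R_P(u,\txi)\circ I_P(\sigma_h)=I_P\bigl(\sigma_{\txi\circ h\circ\eta(x_u)\inv}\bigr)\circ R_P(u,\eta(x_u)),
\]
and restriction to $\pi_\eta$ completes (2).

For (3), take for $\eta$ the representation of $\cS_\phi$ induced from $\xi$.
Its restriction to $\cS_M$ is a direct sum indexed by $\cS_\phi/\cS_M$, and so is $I_P(\sigma_\eta)$.
By Frobenius reciprocity, $j$ is the projection from $I_P(\sigma_\eta)^{W_\sigma}$ to the summand $I_P(\sigma_\xi)$ indexed by $1$.
The group $W_\sigma$ permutes the summands through its map to $W_\phi/W_\phi^\circ=\cS_\phi/\cS_M$.
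If $W_\sigma=W_\phi$, it permutes them transitively, so $j$ is injective.
The stabilizer of a summand is $W_\sigma\cap W_\phi^\circ$.
If this group acts trivially on $I_P(\sigma)$, then it acts trivially on $I_P(\sigma_\eta)$ by Theorem \ref{discrete}.
Summing over an orbit then shows that $j$ is surjective.
\end{proof}

\section{Preparations for the proof of Proposition \ref{key}}\label{prep}
In this section we construct $\rho_P$ and prove (a) and (b).

\subsection{Eisenstein series and constant terms}
For $P=MN\in\mathcal{P}(M)$, consider the maps $\fp:\Bun_P\to\Bun_G$ and $\fq:\Bun_P\to\Bun_M$.
Let $\omega_P=\det\Lie N$.
An $M$-bundle of degree $\nu$ and the character $\omega_P$ give a line bundle, whose degree we denote by $d_P(\nu)$.
Up to a fixed sign, $d_P$ is the pairing with $\omega_P$.

Let $\cD_P=\delta_P^{1/2}[\dim\Bun_P]$ be the invertible sheaf on $\Bun_M$ defined in \cite[\S2.1]{hhs}.
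The map $\fq$ is cohomologically smooth with dualizing complex $\fq^*\cD_P^2$ (\cite{hi}, \cite[\S2.1]{hhs}).
Its fibres are iterated fibrations in the stacks $[H^1(\mathcal{E})/H^0(\mathcal{E})]$ attached to vector bundles $\mathcal{E}$, and these have trivial homology \cite[\S2]{hi}.
Thus we can fix isomorphisms
\begin{equation}\label{q}
\fq_!\C\cong\cD_P^{-2},\qquad \cD_P\otimes\cD_{\bP}\cong\C.
\end{equation}
Put
\[
\Eis_P(B)=\fp_!\fq^*(B\otimes\cD_P),\qquad \CT_P(\cF)=\cD_P\otimes\fq_!\fp^*\cF.
\]
The pairs of everywhere opposite reductions form an open substack $\Bun_M$ of $\Bun_P\times_{\Bun_G}\Bun_{\bP}$.
The diagonal is closed in $\Bun_P\times_{\Bun_G}\Bun_P$.
Together with \eqref{q}, these two substacks give natural maps
\[
\iota_B:B\lra\CT_{\bP}\Eis_P(B),\qquad \epsilon_B:\CT_P\Eis_P(B)\lra B.
\]
We have $\fq\inv(\Bun_M^0)=\bigsqcup_b[*/P_b(F)]$.
Hence $\Eis_Pi_!=i_!I_P$ and $i^*\CT_P=r_Pi^*$.
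Over $\Bun_M^0$ the two substacks are the open and the closed Bruhat cell.
So $\iota$ and $\epsilon$ restrict to the maps of \S\ref{unnorm}, up to a nonzero scalar for each $b$.

\begin{lem}\label{ss}
Suppose that a $P$-bundle of degree $\nu$ induces a $G$-bundle in $\Bun_G^0$.
Then $d_P(\nu)\leq0$.
If equality holds, then $\nu=0$ and the induced $M$-bundle lies in $\Bun_M^0$.
In particular, $i^*\Eis_P(B)=I_P(i^*B)$ if $B$ is supported in degree $0$.
\end{lem}
\begin{proof}
All vector bundles associated with the $G$-bundle are semistable of slope $0$.
So every dominant character of a parabolic reduction gives a line bundle of degree $\leq0$.
Since $\omega_P$ is strictly dominant, we have $d_P(\nu)\leq0$, with equality only for $\nu=0$.
Suppose that $\nu=0$ and that the $M$-bundle is not semistable.
Its Harder--Narasimhan reduction then gives a reduction to some $P_1\subset P$ on which $\omega_{P_1}$ has positive degree.
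This is a contradiction.
\end{proof}

\subsection{The filtration by degree}
\begin{prop}\label{filt}
Let $V\in\Rep((\LG)^I)$.
The objects $T_V\Eis_P(B)$ and $\CT_P(T_V\cF)$ have finite $W_F^I$-equivariant filtrations with graded pieces
\[
\Eis_P(T_{V_\nu}B)\qquad\text{and}\qquad T_{V_\nu}\CT_P(\cF),
\]
respectively.
They are functorial in $B$, $\cF$, and $V$, and compatible with fusion.
\end{prop}
\begin{proof}
Let $\Hck_P=\bigsqcup_\nu\Hck_P^\nu$ be the stack of modifications of $P$-bundles, decomposed by degree.
At a geometric point, a reduction to $P$ extends uniquely across a modification.
By \cite[Proposition VI.3.1]{fs}, the $\Hck_P^\nu$ form a locally closed stratification of $\Bun_P\times_{\Bun_G,h_1}\Hck_G$, and also of $\Hck_G\times_{h_2,\Bun_G}\Bun_P$.
In the first space each locus $d_P(\nu)\leq k$ is open, since the degree of a saturated line subbundle can only jump up.
In the second space each locus $d_P(\nu)\geq k$ is open, for the same reason.
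Only the weights $\nu$ of $V$ occur on the support of $\Sat_V$.
Excision gives the filtrations.

Let $r:\Hck_P\to\Hck_M$ be the projection, and define the kernel
\begin{equation}\label{K}
\cK_P(V)=r_!(\Sat_V|_{\Hck_P})\otimes h_1^*\cD_P\otimes h_2^*\cD_P.
\end{equation}
For $k=1,2$, the map $r$ factors through $\Hck_M\times_{h_k,\Bun_M}\Bun_P$.
The direct image of $\Sat_V$ on this stack is pulled back from a sheaf $\cK_k$ on $\Hck_M$, because the positive loop group of $N$ is pro-unipotent \cite[Lemma VI.4.1]{fs}.
By \eqref{q},
\[
\cK_P(V)=\cK_2\otimes h_1^*\cD_P\otimes h_2^*\cD_P\inv=\cK_1\otimes h_1^*\cD_P\inv\otimes h_2^*\cD_P.
\]
Base change and the projection formula identify the first associated graded object with $\Eis_P(T_{\cK_P(V)}B)$, by means of $\cK_2$.
They identify the second with $T_{\cK_P(V)}\CT_P(\cF)$, by means of $\cK_1$.

One of the $\cK_k$ is the constant term of $\Sat_V$.
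By \cite[Proposition VI.9.6, \S VI.11, \S IX.7.1]{fs}, this is the Satake sheaf of $V|_{(\LM)^I}$ up to a shift and a half-integral Tate twist, both determined by $\omega_P$.
By local class field theory, $h_1^*\cD_P\otimes h_2^*\cD_P\inv$ is a shift and a twist of the same kind, and the two cancel.
This is the computation by which normalized induction corresponds to the untwisted embedding $\LM\subset\LG$ in \cite[\S IX.7]{fs}.
The embeddings attached to different $P$ are conjugate under $\hat G^\Gamma$.
So we can fix isomorphisms
\begin{equation}\label{kappa}
\cK_P(V)\cong\Sat_{V|_{(\LM)^I}},
\end{equation}
functorial in $V$, compatible with fusion, and given by \eqref{q} for $V=1$.
\end{proof}

It follows that an excursion morphism for $G$ preserves these filtrations, and acts on the graded pieces through its restriction to $M$.
For $V=V'=1$, this says that $\Eis_P$ and $\CT_P$ are compatible with excursion operators.

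Now take $B=i_!\tau$ and restrict the first filtration to $\Bun_G^0$.
By Lemma \ref{ss}, the stratum $\nu=0$ becomes closed, and it contributes $I_P(\sT_V\tau)$.
We define $\rho_P$ to be the restriction to this stratum.
Its fibre is filtered by the objects $i^*\Eis_P(T_{V_\nu}i_!\tau)$ with $\nu\neq0$.
This proves Proposition \ref{key} (a).

\subsection{A rigidity lemma}
We next show that the choice of \eqref{kappa} matters very little.
For $U\in\Rep((\LM)^I)$, we call an automorphism of the sheaf $\Sat_U$ on $\Hck_M$ a \emph{kernel automorphism} of $U$.
It induces a natural automorphism of $T_U$, which we denote by the same letter.

Over a connected component of the source $\Bun_M$, the map from $\Hck_M$ to a truncated local Hecke stack is cohomologically smooth with connected fibres.
So pullback along it is fully faithful on Satake sheaves.
Hence a kernel automorphism is a family of automorphisms of the representation $U$, indexed by the components of $\Bun_M$.

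\begin{lem}\label{rigid}
Let $c_V\in\End(V)$ be natural in $V\in\Rep(\LG)$, with $c_1=1$.
Suppose that $c_{V\otimes V'}$ commutes with $\LM\times\LM$ for all $V$ and $V'$.
Then $c_V$ acts on the $\zeta$-eigenspace of $Z$ by a scalar that depends only on $\zeta$, and this scalar is $1$ for $\zeta=1$.
\end{lem}
\begin{proof}
By naturality, there is a linear form $c$ on $\cO(\LG)$ that sends the matrix coefficient $g\mapsto\langle v^*,gv\rangle$ to $\langle v^*,c_Vv\rangle$.
Commutation with $(1,m)$ says that $c$ kills $f\cdot(f'-f'\circ\Ad(m))$ for all $f,f'\in\cO(\LG)$ and $m\in\LM$.
These elements span the ideal of the centralizer of $\LM$.
This group scheme is reduced, since the characteristic is zero, and so it is $Z$.
Thus $c$ is a linear form on $\cO(Z)$, and the scalar is $c(\zeta)$.
\end{proof}

If the $c_V$ are invertible, they therefore act on $\sT_V\tau$ by a universal constant, for every representation $\tau$ of $M(F)$.

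\begin{proof}[Proof of Proposition \ref{key} (b)]
Conjugation by $n_w$ identifies the stratifications for $P$ and $wP$ over $\Hck_G$.
So (b) holds with $c=1$ if $t_{w,V}$ is replaced by the resulting isomorphism $\theta_{w*}\cK_P(V)\cong\cK_{wP}(V)$.
Under \eqref{kappa}, this isomorphism differs from $t_{w,V}$ by a kernel automorphism.
Let $c_V$ be its member on the component of the trivial bundle.
Both isomorphisms are natural in $V$, trivial for $V=1$, and defined for two legs compatibly with fusion.
Hence Lemma \ref{rigid} applies to $c_V$.
\end{proof}

\begin{lem}\label{stages}
Let $Q\supset P$ be a parabolic subgroup with Levi subgroup $L\supset M$.
Then $\rho_P=c\cdot I_Q(\rho_{P\cap L})\circ\rho_Q$ with a universal constant $c$.
\end{lem}
\begin{proof}
We have $\Bun_P=\Bun_Q\times_{\Bun_L}\Bun_{P\cap L}$, and likewise for the Hecke stacks.
Both sides are therefore the restriction to the same closed stratum.
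They differ only in the identification of its kernel with a Satake sheaf, which is made in one step on the left and in two steps on the right.
Lemma \ref{rigid} applies to the difference, as in the previous proof.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{proof}
It remains to prove (c).
We first split the filtrations, and then compare the splittings on the closed and on the open Bruhat cell.

\subsection{Splitting the filtrations}\label{split}
Fix a Frobenius element $\gamma\in W_F$.
Call a semisimple element $s\in\hat M\gamma\subset\LM$ \emph{separating} if, for every $V\in\Rep(\LG)$, its sets of eigenvalues on the different $V_\nu$ are disjoint.
Let $\tau$ be irreducible with parameter $\phi$.
The parameter of $\tau_a$ takes the value $a^{\pm1}\phi(\gamma)$ at $\gamma$, and this is separating for very general $a$.

Fix a separating $s$.
For $H=G$ or $M$, let $\cO_H^\gamma$ be the ring of $\hat H$-invariant functions on $\hat H\gamma$.
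It acts on $D(\Bun_H)$ by excursion operators.
Let $D(\Bun_H)_s$ be the full subcategory of objects killed by a power of the maximal ideal of $s$.
It is stable under cones, summands, and Hecke operators, and $\Eis_P$ maps $D(\Bun_M)_s$ to $D(\Bun_G)_s$.

The ring $\cO_M^\gamma$ is finite over $\cO_G^\gamma$.
So for $\cF\in D(\Bun_G)_s$, the object $\CT_P(\cF)$ is a finite sum of generalized eigenspaces of $\cO_M^\gamma$.
From now on, $\CT_P(\cF)$ denotes the summand at $s$.
Passing to this summand commutes with Hecke operators, and for $B\in D(\Bun_M)_s$ the maps $\iota_B$ and $\epsilon_B$ factor through it.

For $B\in D(\Bun_M)_s$, the Cayley--Hamilton identity shows that $\gamma$ on $T_{V_\nu}B$ is killed by a power of the characteristic polynomial of $s$ on $V_\nu$.
These polynomials are pairwise coprime.
So the primary decomposition under $\gamma$ splits the filtrations of Proposition \ref{filt}.
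We obtain isomorphisms
\[
\alpha_V(B):T_V\Eis_P(B)\cong\Eis_P(T_VB),\qquad \beta_V(\cF):\CT_P(T_V\cF)\cong T_V\CT_P(\cF),
\]
natural in $V$, $B\in D(\Bun_M)_s$, and $\cF\in D(\Bun_G)_s$.
Explicitly, take an open union of strata in which a given stratum is closed.
The direct image from this union maps to the direct image from the whole space and to that from the stratum.
Both maps are isomorphisms on the relevant primary summand.
This description is transitive under refinement of strata.

\begin{lem}\label{comp}
For $V,V'\in\Rep(\LG)$, there are kernel automorphisms $\lambda$ and $\lambda'$ of $V\boxtimes V'\in\Rep(\LM\times\LM)$, independent of $s$, $B$, and $\cF$, such that
\begin{align*}
\alpha_{V\otimes V'}(B)&=\Eis_P(\lambda)\circ\alpha_V(T_{V'}B)\circ T_V(\alpha_{V'}(B)),\\
\beta_{V\otimes V'}(\cF)&=\lambda'\circ T_V(\beta_{V'}(\cF))\circ\beta_V(T_{V'}\cF).
\end{align*}
\end{lem}
\begin{proof}
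The functor $T_{V\boxtimes V'}=T_VT_{V'}$ is computed on the stack of chains of two modifications with independent legs.
Given a $P$-reduction of the first bundle, stratify this stack by the degrees $\nu'$ and $\nu$ of the two steps.
The stratum $(\nu,\nu')$ contributes $\Eis_P(T_{V_\nu}T_{V'_{\nu'}}B)$.
The commuting operators $(\gamma,1)$ and $(1,\gamma)$ separate these contributions, and identify each with a primary summand of $T_VT_{V'}\Eis_P(B)$.

We can make this identification in two steps.
If we stratify first by $\nu'$ and then by $\nu$, we obtain $\alpha_V(T_{V'}B)\circ T_V(\alpha_{V'}(B))$.
If we stratify first by $\nu+\nu'$, we obtain $\alpha_{V\otimes V'}(B)$, by fusion.
The remaining refinement then comes from a filtration of the kernel $\cK_P(V\boxtimes V')$, whose graded pieces are the Satake sheaves of $V_\nu\boxtimes V'_{\nu'}$.
By full faithfulness and the semisimplicity of $\Rep(\LM\times\LM)$, this filtration of kernels splits.
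The induced splitting is $W_F^2$-equivariant, so it is the primary decomposition.
Comparing it with \eqref{kappa} gives $\lambda$.
The same argument, starting from a reduction of the last bundle, gives $\lambda'$.
\end{proof}

\subsection{The closed cell}
\begin{lem}\label{closed}
For $B\in D(\Bun_M)_s$, we have
\[
\epsilon_{T_VB}\circ\CT_P(\alpha_V(B))=T_V(\epsilon_B)\circ\beta_V(\Eis_P(B))
\]
as maps $\CT_PT_V\Eis_P(B)\to T_VB$.
\end{lem}
\begin{proof}
The source is a direct image from $\Bun_P\times_{\Bun_G}\Hck_G\times_{\Bun_G}\Bun_P$.
The locus where the two reductions agree away from the leg is closed, and it is $\Hck_P$.
By \eqref{K} and \eqref{kappa}, restriction to it is a map to $T_VB$.
This map commutes with $\gamma$, so it is determined by its effect on the graded pieces of either filtration.

For the filtration of $T_V\Eis_P(B)$, the stratum of degree $\nu$ is $\Hck_P^\nu\times_{h_2,\Bun_G}\Bun_P$.
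In it, $\Hck_P^\nu$ is the base change of the diagonal that defines $\epsilon$.
So the restriction map is the left side.
For the other filtration the stratum is $\Bun_P\times_{\Bun_G,h_1}\Hck_P^\nu$, and in the same way the restriction map is the right side.
\end{proof}

\subsection{The open cell}
Write $\Phi=\CT_{\bP}\Eis_P$.
From $\alpha$ for $P$ and $\beta$ for $\bP$ we form the isomorphism
\[
\Theta_V(B)=\beta_V(\Eis_P(B))\circ\CT_{\bP}(\alpha_V(B))\inv:\Phi(T_VB)\cong T_V\Phi(B).
\]
It commutes with $\gamma$, and hence preserves the decomposition $V=\bigoplus_\nu V_\nu$.
We have to compare the two maps
\[
x_V(B)=T_V(\iota_B),\qquad y_V(B)=\Theta_V(B)\circ\iota_{T_VB}
\]
from $T_VB$ to $T_V\Phi(B)$.

Let $\hat N\subset\hat G$ be generated by the root subgroups on which $d_P$ is negative.
It is the unipotent radical of a $\Gamma$-stable parabolic subgroup with Levi subgroup $\hat M$.
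Put $V^{\mathrm{top}}=V^{\hat N}$.
If $V$ is irreducible, then $V^{\mathrm{top}}=V_{\nu_0}$, where $\nu_0$ is the unique weight of $V$ at which $d_P$ is minimal.

\begin{lem}\label{top}
There is a kernel automorphism $c$ of $V^{\mathrm{top}}$, independent of $s$ and $B$, such that $y_V(B)=x_V(B)\circ c$ on $T_{V^{\mathrm{top}}}B$.
\end{lem}
\begin{proof}
We may assume that $V$ is irreducible.
The object $\CT_{\bP}T_V\Eis_P(B)$ is a direct image from the support $\mathcal{Z}$ of $\Sat_V$ in
\[
\Bun_P\times_{\Bun_G}\Hck_G\times_{\Bun_G}\Bun_{\bP}.
\]
At a geometric point of $\mathcal{Z}$, both reductions extend across the modification.
So the source $\mathcal{E}_1$ and the target $\mathcal{E}_2$ each carry a $P$-reduction and a $\bP$-reduction.
Let $\nu$ and $\nu'$ be the degrees of the modifications of $P$-bundles and of $\bP$-bundles.
Both are weights of $V$.

The $P$-stable line $\det\Lie N$ in $\bigwedge^{\dim N}\Lie G$ has a $\bP$-stable complement.
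Hence $\mathcal{E}_k$ gives a map $f_k:\mathcal{L}_k\to\mathcal{L}_k'$ between the line bundles attached to $\omega_P$ and its two reductions.
This map is invertible exactly where the reductions are opposite, and $f_1=f_2$ away from the leg.
If these maps are nonzero, then $z_k=\deg\mathcal{L}_k'-\deg\mathcal{L}_k$ is the number of zeros of $f_k$.
Therefore
\begin{equation}\label{zeros}
z_1\geq0,\qquad z_2\geq0,\qquad z_2-z_1=d_P(\nu')-d_P(\nu).
\end{equation}
Consider the substacks
\[
\mathcal{Z}_1=\{\nu=\nu_0,\ f_2\text{ invertible}\},\qquad \mathcal{Z}_2=\{\nu'=\nu_0,\ f_1\text{ invertible}\}.
\]
They are open by the proof of Proposition \ref{filt}, since $d_{\bP}=-d_P$.
On $\mathcal{Z}_1$, we get from \eqref{zeros} that $-z_1=d_P(\nu')-d_P(\nu_0)\geq0$.
So $z_1=0$ and $\nu'=\nu_0$.
On $\mathcal{Z}_2$, we get $z_2=d_P(\nu_0)-d_P(\nu)\leq0$.
So $z_2=0$ and $\nu=\nu_0$.
Thus $\mathcal{Z}_1=\mathcal{Z}_2$.
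On this substack the modification preserves a pair of opposite reductions, so its two maps to $\Hck_M$, through $P$ and through $\bP$, coincide.

On the summand $V^{\mathrm{top}}$, the maps $\alpha_V\inv$ and $\beta_V\inv$ are induced by the inclusions of the open strata.
Hence, by base change, $\beta_V\inv\circ y_V(B)$ is induced there by the inclusion of $\mathcal{Z}_1$, and $\beta_V\inv\circ x_V(B)$ by the inclusion of $\mathcal{Z}_2$.
In each case the direct image on $\Hck_M$ of $\Sat_V\otimes h_1^*\cD_P\otimes h_2^*\cD_{\bP}$, taken from this open substack, is identified with $\Sat_{V^{\mathrm{top}}}$.
The two identifications differ by a kernel automorphism.
\end{proof}

\begin{lem}\label{allweights}
For every $V\in\Rep(\LG)$ there is a kernel automorphism $c_V$ of $V$, independent of $s$ and $B$, such that $y_V(B)=x_V(B)\circ c_V$.
\end{lem}
\begin{proof}
By Lemma \ref{comp} and the naturality of $\beta$ and $\iota$, we have
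\begin{equation}\label{yy}
y_{V\otimes V'}(B)=\lambda'\circ T_V(\Theta_{V'}(B))\circ y_V(T_{V'}B)\circ\lambda\inv.
\end{equation}
Let $\chi=(\det\Lie\hat N)^{\otimes k}$, a character of $\LM$.
Let $V'$ be the irreducible representation of $\LG$ generated by this line in $(\bigwedge^{\dim\hat N}\Lie\hat G)^{\otimes k}$, so that $V'^{\mathrm{top}}=\chi$.
Let $q:V\otimes V'\to V\otimes\chi$ be the projection along the other weights of $V'$.
Put
\[
U=(V\otimes V')^{\mathrm{top}}=\Hom_{\hat N}(V'^\vee,V).
\]
Over the enveloping algebra of $\Lie\hat N$, the module $V'^\vee$ is generated by the line $\chi\inv$.
The degrees of its relations tend to infinity with $k$, and elements of large degree kill $V$.
So for large $k$, the map $q$ restricts to an isomorphism $q_U:U\to V\otimes\chi$.

Since $T_\chi$ is an autoequivalence, we may write $B=T_\chi B_0$ with $B_0\in D(\Bun_M)_s$.
Let $\Theta:\Phi(B)\cong T_\chi\Phi(B_0)$ be the component of $\Theta_{V'}(B_0)$ on $\chi$.
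The automorphisms $\lambda$ and $\lambda'$ commute with $q$, because they commute with $A\times A$.
So \eqref{yy} gives
\begin{equation}\label{py}
\lambda'^{-1}\circ q\circ y_{V\otimes V'}(B_0)=T_V(\Theta)\circ y_V(B)\circ\lambda\inv\circ q.
\end{equation}
Lemma \ref{top} for $V'$ gives $T_\chi(\iota_{B_0})=\Theta\circ\iota_B\circ c_\chi\inv$, with a kernel automorphism $c_\chi$ of $\chi$.
As $\lambda'$ is a natural automorphism of $T_VT_\chi$, it follows that
\begin{equation}\label{px}
\lambda'^{-1}\circ q\circ x_{V\otimes V'}(B_0)=T_V(\Theta)\circ x_V(B)\circ c_\chi\inv\circ\lambda'^{-1}\circ q.
\end{equation}
Finally, Lemma \ref{top} for $V\otimes V'$ gives $y_{V\otimes V'}(B_0)=x_{V\otimes V'}(B_0)\circ c_U$ on $T_UB_0$.
Restrict \eqref{py} and \eqref{px} to $T_UB_0$ and cancel the isomorphism $T_V(\Theta)$.
We obtain
\[
y_V(B)=x_V(B)\circ\bigl(c_\chi\inv\,\lambda'^{-1}\,q_U\,c_U\,q_U\inv\,\lambda\bigr).
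\]
The last factor is a kernel automorphism of $V\otimes\chi$, which is the same as a kernel automorphism of $V$.
\end{proof}

\begin{prop}\label{open}
On the component of the trivial bundle, $c_V$ acts on the $\zeta$-eigenspace of $Z$ by a scalar that depends only on $\zeta$, and this scalar is $1$ for $\zeta=1$.
\end{prop}
\begin{proof}
Take $B=i_!\tau_a$, with $\tau$ an irreducible representation of $M(F)$ and $a$ very general.
By \eqref{char}, $\iota_B$ has a left inverse, and hence so does $x_V(B)$.
Moreover $T_UB\neq0$ for $U\neq0$, since $B$ is a summand of $T_{U^\vee}T_UB$.
Therefore the equation $y_V(B)=x_V(B)\circ c_V$ determines $c_V$ on this component.
It follows that $c_V$ is natural in $V$, and that $c_1=1$.

Apply Lemma \ref{allweights} to $V$ and then to $V'$ in \eqref{yy}.
This gives
\[
y_{V\otimes V'}(B)=x_{V\otimes V'}(B)\circ\lambda'\circ T_V(c_{V'})\circ c_V\circ\lambda\inv.
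\]
Here $c_V$ is evaluated on the components that support $T_{V'}B$, which correspond to the $Z$-eigenspaces of $V'$.
Each of the last four factors commutes with $\LM\times\LM$.
By uniqueness, so does $c_{V\otimes V'}$.
Now apply Lemma \ref{rigid}.
\end{proof}

\subsection{End of the proof}
Let $\tau$ be irreducible and $a$ very general, and put $B=i_!\tau_a$.
Then $B\in D(\Bun_M)_s$ for a separating $s$.
By the description in \S\ref{split}, $\rho_P$ is the restriction to $\Bun_G^0$ of the component $\nu=0$ of $\alpha_V(B)$.
So it is split surjective.

First let $P'=\bP$.
Let $J:\Eis_P(B)\to\Eis_{\bP}(B)$ be the map with $\epsilon_B\circ\CT_{\bP}(J)\circ\iota_B=1$.
By \eqref{char}, it is $J_{\bP|P}(\tau_a)$ for the normalization of measures given by \eqref{q}.
Write $\bar\alpha_V$ for the isomorphism $\alpha_V$ attached to $\bP$, and put
\[
J'=\bar\alpha_V(B)\circ T_V(J)\circ\alpha_V(B)\inv:\Eis_P(T_VB)\lra\Eis_{\bP}(T_VB).
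\]
Use Lemma \ref{closed} for $\bP$ and the naturality of $\beta$, and then Lemma \ref{allweights}.
We get
\begin{align*}
\epsilon_{T_VB}\circ\CT_{\bP}(J')\circ\iota_{T_VB}
&=T_V\bigl(\epsilon_B\circ\CT_{\bP}(J)\bigr)\circ y_V(B)\\
&=T_V\bigl(\epsilon_B\circ\CT_{\bP}(J)\circ\iota_B\bigr)\circ c_V=c_V.
\end{align*}
The map $J'$ commutes with $\gamma$, so it preserves the summand $\nu=0$.
Restrict this summand to $\Bun_G^0$ and take cohomology.
By Lemmas \ref{ss} and \ref{twist}, we obtain a map
\[
J'_0:I_P(\sH_V(\tau)_a)\lra I_{\bP}(\sH_V(\tau)_a)
\]
such that
\[
J'_0\circ\rho_P=\rho_{\bP}\circ\sH_V(J),\qquad \epsilon\circ r_{\bP}(J_0')\circ\iota=c_V.
\]
By Proposition \ref{open}, $c_V$ is a universal constant here.
So \eqref{char} shows that $J'_0$ is this constant times $J_{\bP|P}(\sH_V(\tau)_a)$, again for the measures given by \eqref{q}.
Passing to the measures fixed in \S\ref{unnorm} multiplies the constant by a function of $b$.
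This function is $1$ at $b=1$, because there the same measure occurs on both sides.
This proves (c) for $P'=\bP$.

Next let $P$ and $P'$ be adjacent.
They lie in a parabolic subgroup $Q$ with a Levi subgroup $L$ in which they become opposite, and $J_{P'|P}=I_Q(J_{P'\cap L|P\cap L})$.
So (c) follows from the case just proved for $L$, the naturality of $\rho_Q$, and Lemma \ref{stages}.
The general case follows by composing along a minimal gallery from $P$ to $P'$.
This completes the proof of Proposition \ref{key}, and with it the proofs of Theorems \ref{main} and \ref{discrete}. \qed

\end{document}
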